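# The growth rate of Zariski tuples and of rigid isotopy classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest Zariski tuple of plane curves of degree $d$ has $\exp(\Theta(d^2))$ members. For irreducible curves we construct tuples of size $\exp(cd^2/\log d)$. The constructions adapt Shimada's method of recording many discrete choices in a branched cover of the plane. We also prove that, for fixed $n\ge2$, smooth real hypersurfaces of degree $d$ in $\mathbb P^n$ form $\exp(\Theta(d^n))$ rigid isotopy classes. This closes the logarithmic gap left by Orevkov and Kharlamov.

## 1. Introduction

Plane curves are complex, projective and reduced. The *combinatorial type* of a curve records the degrees of its components, the topological types of its singular points, and the component containing each local branch. The *embedded type* of $C$ is the homeomorphism type of $(\mathbb P^2,C)$. A *Zariski tuple* is a set of curves with one combinatorial type and pairwise different embedded types [ACT].

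For curves of degree $d$, let:

- $Z(d)$ be the largest size of a Zariski tuple;
- $Z^{\rm irr}(d)$ be the largest size of a Zariski tuple of irreducible curves;
- $E(d)$ be the number of equisingular deformation classes, over all combinatorial types.

Then $Z^{\rm irr}(d)\le Z(d)\le E(d)$. We ask how fast these numbers grow.

### Previous results

The following are the best results known to me.

- Artal Bartolo and Tokunaga [AT] found tuples of size linear in $d$.
- Lönne and Penegini [LP] proved $\log_2 Z^{\rm irr}(d)\ge(4d/7)^{1/(2+\varepsilon)}$ for every $\varepsilon>0$ and infinitely many $d$. Their curves have only nodes and cusps.
- Degtyarev [Deg] found $\exp(cd)$ deformation classes with one combinatorial type. He left open whether their embedded types differ, and suggested that much larger collections exist.
- Shimada [S] used the action of $W(E_8)$ on $120$ splitting conics to show $Z(127)>2.77\cdot10^{26}$.

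Thus the known lower bounds were at most exponential in $d$, even for deformation classes.

Over $\mathbb R$, let $R(n,d)$ be the number of *rigid isotopy classes* of smooth real hypersurfaces of degree $d$ in $\mathbb P^n$. These are the connected components of the complement of the real discriminant. Let $I(n,d)\le R(n,d)$ be the number of isotopy types of their real loci. Determining these numbers is the counting form of the first part of Hilbert's sixteenth problem.

Orevkov and Kharlamov [OK] proved $\log I(n,d)\ge c_nd^n$ for $n\ge2$ and large $d$, and $\log I(2,d)=\Theta(d^2)$. The best upper bound known to me for $R(n,d)$, even for $n=2$, is $\exp(O(d^n\log d))$. It comes from applying general Betti number bounds to the discriminant; see [OK, LS].

### New results

**Theorem A.** We have
$$2^{\,d^2/18-O(d\log d)}\le Z(d)\le E(d)\le(27/4)^{(d-1)^2}.$$
In particular, $\log Z(d)$ and $\log E(d)$ are both $\Theta(d^2)$. The lower bound is attained by curves with only nodes and tacnodes.

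In Shimada's degree the construction gives $Z(127)>10^{206}$.

**Theorem B.** There is $c>0$ such that $Z^{\rm irr}(d)\ge\exp(cd^2/\log d)$ for all large $d$ divisible by $12$.

**Theorem C.** For $n,d\ge2$,
$$\log R(n,d)\le\binom{n+d}{n}\log3+6(n+1)(12d)^n.$$
Hence, by [OK], $\log R(n,d)$ and $\log I(n,d)$ are both $\Theta(d^n)$ for each fixed $n\ge2$.

The constants are not optimized. I do not know whether the logarithm in Theorem B can be removed. The curves in that theorem have non-simple singularities, so the lower bound of [LP] is not improved within the class of curves with only nodes and cusps.

### Method

Shimada selects curves from a large supply of curves that split in a double plane. He shows that the topology of the cover remembers the selection up to a finite group, and divides the number of selections by the order of that group.

In §2 we replace his fixed $E_8$ configuration by one in which every pairwise intersection sign can be prescribed. In §3 the selections are stored in the local monodromy of a four-sheeted cover, which allows the curve to be irreducible. The upper bounds in §§4–5 need separate arguments. Each improves a Bézout estimate by a factorial.

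## 2. The lower bound in Theorem A

Fix $k\ge4$ and $m\ge k-2$. A curve *of type $(k,m)$* is a union $B+L_1+\dots+L_k$ such that:

- $B$ is smooth of degree $2m$;
- the $L_i$ are distinct lines, and no three are concurrent;
- $B$ contains no point $L_i\cap L_j$;
- each $L_i$ is simply tangent to $B$ at $m$ distinct points.

These curves have one combinatorial type, with $\binom k2$ nodes and $km$ tacnodes.

A *signing* is a family $\epsilon_{ij}=\epsilon_{ji}\in\{\pm1\}$, for $i\ne j$ in $\{1,\dots,k\}$. The group $\{\pm1\}^k\rtimes S_k$ acts on signings by relabelling and by $\epsilon_{ij}\mapsto s_is_j\epsilon_{ij}$. The orbits are the isomorphism classes of *two-graphs*. Let $t_k$ be their number. Since $(-1,\dots,-1)$ acts trivially,
$$t_k\ge\frac{2^{\binom k2}}{2^{k-1}k!}=\frac{2^{\binom{k-1}2}}{k!}.\tag{1}$$

Bannai and Ohno [BO] used two-graphs to study bitangents of quartics; see also Shirane's splitting graphs [Shi]. We show that in our range every two-graph occurs and that it is a complete invariant.

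**Proposition 1.** Curves of type $(k,m)$ have exactly $t_k$ embedded types.

*Proof.* **The invariant.** Let $F$ be an equation of $B$. Then $F|_{L_i}=h_i^2$ for a binary form $h_i$ of degree $m$, unique up to sign. Choose a vector $p_{ij}=p_{ji}$ representing $L_i\cap L_j$, and put
$$\epsilon_{ij}=h_i(p_{ij})/h_j(p_{ij})\in\{\pm1\}.$$

Since $H_1(\mathbb P^2\setminus B)=\mathbb Z/2m$, the complement of $B$ has a unique connected double cover, namely $w^2=F$. The preimage of $L_i\setminus B$ has two components $L_i^\pm=\{w=\pm h_i\}$. We have $\epsilon_{ij}=1$ exactly when $L_i^+$ meets $L_j^+$. (In the compact double plane, the classes $[L_i^+]-[L_i^-]$ have pairwise products $2\epsilon_{ij}$. They play the role of Shimada's roots.)

Consider a homeomorphism of $\mathbb P^2$ carrying one curve of type $(k,m)$ to another. It preserves the singular points, since these are the points where the curve is not a manifold. Hence it maps irreducible components to irreducible components. It matches the two curves $B$, the only components of positive genus.

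The homeomorphism therefore lifts to the double covers, where it matches the pairs $\{L_i^+,L_i^-\}$ up to relabelling. So the orbit of $\epsilon$ depends only on the embedded type.

**Every signing occurs.** Fix $\epsilon$ and $k$ lines with no three concurrent. Let $H_\epsilon$ be the vector space of tuples $(h_i)$, with $h_i\in H^0(L_i,\mathcal O(m))$, satisfying
$$h_i(p_{ij})=\epsilon_{ij}h_j(p_{ij})\qquad(i<j).$$
A binary form of degree $m\ge k-2$ can take arbitrary values at $k-1$ distinct points. Hence these $\binom k2$ conditions are independent, and each projection $H_\epsilon\to H^0(L_i,\mathcal O(m))$ is onto. For a general element of $H_\epsilon$, every $h_i$ therefore has simple zeros, none at a point $p_{ij}$.

The squares $h_i^2$ agree at the nodes of $L=\bigcup L_i$, so they define a section of $\mathcal O_L(2m)$. It extends to a form $F_0$ on $\mathbb P^2$, because $H^1(\mathbb P^2,\mathcal O(2m-k))=0$. If $\ell$ is an equation of $L$, all extensions are given by
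$$F=F_0+\ell G,\qquad\deg G=2m-k\ge0.$$

For general $G$, Bertini's theorem shows that $\{F=0\}$ is smooth away from the $km$ zeros of the $h_i$. At each such zero $d\ell\ne0$, so $dF=dF_0+G\,d\ell\ne0$ for general $G$. We obtain a curve of type $(k,m)$ with signing $\epsilon$.

**The invariant is complete.** For fixed $\epsilon$, the data $((L_i),(h_i),F)$ form an affine bundle over a vector bundle over the irreducible variety of admissible $k$-tuples of lines. Being of type $(k,m)$ is a Zariski open condition on these data. So the curves with signing $\epsilon$ form a connected equisingular family, and have one embedded type. ∎

For $d\ge11$, let $k$ be the largest integer with $k\le(d+4)/3$ and $k\equiv d\pmod2$. Put $m=(d-k)/2$. Then $k\ge4$, $m\ge k-2$ and $k=d/3+O(1)$. Proposition 1 and (1) give the lower bound in Theorem A.

For $d=127$ we have $k=43$, so $Z(127)\ge2^{861}/43!>10^{206}$.

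## 3. Proof of Theorem B

### 3.1. One singularity with many labels

Let $r\ge2$, $s=2^r$ and $\Sigma=\{0,1\}^r$. For $\sigma\in\Sigma$ put $\phi_\sigma(x)=\sum_{i=1}^r\sigma_ix^i$. Distinct branches $y=\phi_\sigma(x)$ and $y=\phi_\tau(x)$ have intersection number
$$\iota(\sigma,\tau)=\min\{i:\sigma_i\ne\tau_i\}$$
at the origin. The permutations of $\Sigma$ preserving $\iota$ form the automorphism group $A_r$ of the rooted binary tree of height $r$.

A *label* is an $A_r$-orbit of unordered partitions $\Sigma=T\sqcup T'$ into two nonempty sets. Let $M$ be the number of labels, and let $a_r$ be the number of $A_r$-orbits of subsets of $\Sigma$. Splitting the tree at its root gives
$$a_1=3,\qquad a_{r+1}=\binom{a_r+1}{2}\ge a_r^2/2.$$
Thus $a_r\ge2(3/2)^{s/2}$, and
$$M\ge(a_r-2)/2\ge(3/2)^{s/2}-1.\tag{2}$$

Given such a partition, put $u_T=\prod_{\sigma\in T}(y-\phi_\sigma(x))$ and
$$P_T=\big((w-1)^2-u_T\big)\big((w+1)^2-u_{T'}\big).$$
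This is a monic quartic in $w$ with no cubic term. Let $\mathfrak m$ be the maximal ideal of $\mathbb C\{x,y\}$.

**Lemma 2.** Let $P\in\mathbb C\{x,y\}[w]$ be a monic quartic whose coefficients agree with those of $P_T$ modulo $\mathfrak m^{2s}$.

1. The discriminant of $P$ is reduced. It has $s$ smooth branches, indexed by $\Sigma$, with intersection numbers $\iota$.
2. Off the discriminant, the local cover $\{P=0\}$ is a disjoint union of two connected double covers. One ramifies exactly along the branches in $T$, and the other exactly along those in $T'$.

*Proof.* Multiplication of monic quadratics is a local biholomorphism at any coprime pair, in particular at $((w-1)^2,(w+1)^2)$. So $P$ has two quadratic factors, congruent modulo $\mathfrak m^{2s}$ to those of $P_T$. Completing squares gives
$$P=\big((w-\alpha)^2-u\big)\big((w-\alpha')^2-u'\big),\qquad u\equiv u_T,\quad u'\equiv u_{T'}\pmod{\mathfrak m^{2s}}.$$
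The discriminant of $P$ is a unit times $uu'$.

Fix $\sigma\in T$ and substitute $y=\phi_\sigma(x)+x^{r+1}z$. Then $u_T$ takes the form $x^\nu(\pm z+O(x))$, where
$$\nu=r+1+\sum_{\tau\in T\setminus\{\sigma\}}\iota(\sigma,\tau)\le r+1+\sum_{i=1}^ri\,2^{r-i}=2s-1.$$
Elements of $\mathfrak m^{2s}$ become divisible by $x^{2s}$. Hence also $x^{-\nu}u=\pm z+O(x)$. By the implicit function theorem, $u$ vanishes on a branch $y=\phi_\sigma(x)+O(x^{r+1})$.

Since $u(0,y)$ has order $|T|$, Weierstrass preparation shows that $u$ is a unit times the product of the equations of these $|T|$ branches. The same argument applies to $u'$. Both assertions follow. ∎

### 3.2. Prescribing labels on an irreducible curve

Let $d=12e$ and $q=\lfloor e/(2s)\rfloor$, and assume $q\ge1$. Put $\Gamma=\{1,\dots,q\}^2\subset\mathbb C^2$ and $U=\mathbb P^2\setminus\Gamma$.

**Lemma 3.** Assign a partition of $\Sigma$ into two nonempty sets to each point of $\Gamma$. Then there exist an irreducible curve $C$ of degree $d$ and a four-sheeted covering of $\mathbb P^2\setminus C$ such that:

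- near each point of $\Gamma$ they are as in Lemma 2, with the assigned partition;
- all other singularities of $C$ are nodes and ordinary cusps.

*Proof.* The polynomial $\theta(t)=\prod_{i=1}^q(t-i)^{2s}$ has degree at most $e$. Every class in $\mathbb C[x,y]/(\theta(x),\theta(y))$ has a representative of degree less than $2e$, and this ring surjects onto $\prod_{p\in\Gamma}\mathcal O_p/\mathfrak m_p^{2s}$. So there are forms $a_0,b_0,c_0$ of degrees $2e,3e,4e$ such that $w^4+a_0w^2+b_0w+c_0$ satisfies the hypothesis of Lemma 2 at every $p\in\Gamma$, in affine coordinates centred at $p$.

Let $J_j$ be the space of forms of degree $j$ vanishing to order at least $2s$ on $\Gamma$. It contains all degree $j$ multiples of the homogenizations of $\theta(x)$ and $\theta(y)$. For $j>e$, it therefore has no base points on $U$ and defines a map with two-dimensional image.

Consider
$$P=w^4+aw^2+bw+c,\qquad(a,b,c)\in\mathcal A:=(a_0,b_0,c_0)+J_{2e}\oplus J_{3e}\oplus J_{4e},$$
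where $w$ is the fibre coordinate of $\mathcal O(e)$. The discriminant of $P$ is a form of degree $12e$. Let $C$ be its zero divisor. Then $\{P=0\}$ is a four-sheeted covering off $C$, and Lemma 2 applies on $\Gamma$.

*Singularities on $U$.* The evaluation map from $\mathcal A\times U$ to the total space of $\mathcal O(2e)\oplus\mathcal O(3e)\oplus\mathcal O(4e)$ is a submersion. So the sections in a dense Zariski open subset of $\mathcal A$ are transverse on $U$ to the strata of quartics with root multiplicities $(2,1,1)$, $(2,2)$, $(3,1)$ and $(4)$. These strata have codimensions $1,2,2,3$. The first three give smooth points, nodes and ordinary cusps of $C$, respectively. The last is avoided. In particular, $C$ is reduced.

*Irreducibility.* We use Bertini's theorem in the following form: if a morphism from an irreducible variety to projective space has image of dimension at least two, then the preimage of a general hyperplane is irreducible.

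Fix $a$. On the total space of $\mathcal O(e)|_U$, apply the theorem to the system spanned by $4w^3+2aw+b_0$ and $J_{3e}$. It shows that the surface $X=\{\partial_wP=0\}$ is irreducible for general $b$.

The map $X\to U$ is finite and surjective. So we may apply the theorem on $X$ to the system spanned by $w^4+aw^2+bw+c_0$ and $J_{4e}$. For general $c$, the curve $\{P=\partial_wP=0\}$ is irreducible, and so is its image $C\cap U$.

The triples obtained in this way are Zariski dense in $\mathcal A$. Some of them therefore satisfy the transversality condition as well. ∎

### 3.3. Counting

For each set $\Lambda$ of $q^2$ distinct labels, assign representatives to the points of $\Gamma$. Lemma 3 gives a curve $C_\Lambda$ and a covering $\pi_\Lambda$.

The topological type of $(\mathbb P^2,C_\Lambda,\pi_\Lambda)$ determines $\Lambda$. Indeed, $\Gamma$ is the set of points with $s\ge4$ branches. A homeomorphism preserves intersection numbers of branches, since these are the absolute values of linking numbers. The two local components of the covering then determine the partition up to $A_r$.

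By Zariski's theorem, $\pi_1(\mathbb P^2\setminus C)$ is generated by $d$ elements. A fixed complement thus has at most $24^d$ four-sheeted coverings up to isomorphism. Consequently, at most $24^d$ sets $\Lambda$ give the same embedded type.

The combinatorial type of $C_\Lambda$ is determined by its numbers of nodes and cusps, each less than $d^2$. By the pigeonhole principle,
$$Z^{\rm irr}(d)\ge\frac1{24^d\,d^4}\binom M{q^2}.$$

Choose $r$ minimal with $(3/2)^{s/2}\ge d^3+1$. Then $s=O(\log d)$, so $q\ge c'd/\log d$ for some $c'>0$ and all large $d$. By (2), $M\ge d^3$, while $q^2\le d^2$. Therefore
$$\binom M{q^2}\ge(M/q^2)^{q^2}\ge d^{\,q^2}\ge\exp\big(c'^2d^2/\log d\big).$$
This proves Theorem B. ∎

## 4. The upper bound in Theorem A

Let $V$ be the space of complex forms of degree $d\ge2$ in $n+1$ variables. The discriminant $\Delta$ is an irreducible form on $V$ of degree
$$D=(n+1)(d-1)^n.$$
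The incidence variety $\mathcal I=\{(f,x):\nabla f(x)=0\}$ is a vector bundle over $\mathbb P^n$. It maps properly and birationally onto $\{\Delta=0\}$ [GKZ, Ch. 1].

If $\{f=0\}$ has only isolated singularities, let $\mu(f)$ be the sum of their Milnor numbers. The next lemma is known (see [Di]); we recall its proof.

**Lemma 4.** Suppose that $\{f=0\}$ has only isolated singularities and that $g\in V$ vanishes at none of them. Then
$$\operatorname{ord}_{t=0}\Delta(f+tg)=\mu(f).$$
In particular, $\Delta$ has multiplicity $\mu(f)$ at $f$.

*Proof.* By the projection formula, the order is the sum of the local intersection numbers of $\mathcal I$ with $\{f+tg\}\times\mathbb P^n$ at the points $(f,x)\in\mathcal I$. Near such a point, the intersection is defined by
$$f/g+t=0,\qquad\partial_1(f/g)=\dots=\partial_n(f/g)=0.$$
This is a complete intersection whose length is the Milnor number at $x$. Taking $g$ general gives the last assertion. ∎

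Let $W_k\subset\mathbb P(V)$ be the set of hypersurfaces with only isolated singularities and with $\mu\ge k$. By Lemma 4, it is closed in the open set of hypersurfaces with only isolated singularities.

**Proposition 5.** For $0\le k\le D$,
$$\sum_Z\deg\overline Z\le\binom Dk,$$
where $Z$ runs over all irreducible components of $W_k$, of any dimension.

The proof is a weighted version of the Stückrad–Vogel intersection procedure. Using derivatives to bound loci of high multiplicity is also familiar from Demailly's self-intersection inequality [Dem].

*Proof.* Choose a point on each component of $W_k$. Choose $g\in V$ vanishing at no singular point of these finitely many hypersurfaces. Let $U_g$ be the Zariski open set of hypersurfaces whose singular locus misses $\{g=0\}$. Its members have only isolated singularities, and it meets every component of $W_k$.

Write $\Delta(f+tg)=\sum_ic_i(f)t^i$. Then $c_i=\partial_g^i\Delta/i!$ is a form of degree $D-i$. Lemma 4 gives:

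- **(a)** $W_k\cap U_g=\{c_0=\dots=c_{k-1}=0\}\cap U_g$;
- **(b)** for $i<k$, the form $c_i$ vanishes to order at least $k-i$ at every point of $W_k$.

We define cycles $\alpha_0,\dots,\alpha_k$ with nonnegative rational coefficients, possibly of mixed dimension. Degree and multiplicity at a point are extended linearly to such cycles.

Put $\alpha_0=[\mathbb P(V)]$. To obtain $\alpha_{i+1}$ from $\alpha_i$, keep each component $[Y]$ on which $c_i$ vanishes identically. Replace each other component $[Y]$ by
$$\frac1{k-i}\operatorname{div}(c_i|_Y),$$
which is zero if $Y$ is a point.

Since $(D-i)/(k-i)\ge1$, Bézout's theorem gives $\deg\alpha_{i+1}\le\frac{D-i}{k-i}\deg\alpha_i$. Hence
$$\deg\alpha_k\le\binom Dk.\tag{3}$$

For a form $c$ not vanishing identically on $Y$, we have the standard inequality
$$\operatorname{mult}_z\operatorname{div}(c|_Y)\ge\operatorname{ord}_z(c)\operatorname{mult}_zY.$$
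It follows from [F, Cor. 12.4] after cutting by general hyperplanes through $z$. By (b), the multiplicity at a point $z\in W_k$ never decreases in our construction. Thus
$$\operatorname{mult}_z\alpha_k\ge1\qquad(z\in W_k).\tag{4}$$

Every component $Y$ of $\alpha_k$ lies in $\{c_0=\dots=c_{k-1}=0\}$. If $Y$ contains a component $Z$ of $W_k$, then (a) forces $Y=\overline Z$. So for general $z\in Z$, the left side of (4) is the coefficient of $[\overline Z]$ in $\alpha_k$. Each such coefficient is at least $1$, and (3) finishes the proof. ∎

Now let $n=2$. We use the following classical fact.

> The connected components of the sets $W_k\setminus W_{k+1}$ are the equisingular deformation classes, and the embedded type is constant on each of them.

To recall why, it suffices to consider families over smooth connected curves. If the total Milnor number is constant, semicontinuity makes it constant in each Milnor ball. By the non-splitting theorem of Gabrielov, Lazzeri and Lê [Le], each singular point then moves in a $\mu$-constant family. For plane curves such a family is equisingular and Whitney regular [LR, T]. Thom's first isotopy lemma trivializes the family of pairs.

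Put $\kappa=(d-1)^2$, so that $D=3\kappa$. Bézout's theorem for the two partial derivatives, in an affine chart containing all singular points, gives $\mu\le\kappa$. The set $W_k\setminus W_{k+1}$ is open in $W_k$, so by Proposition 5 it has at most $\binom{3\kappa}k$ connected components. Therefore
$$E(d)\le\sum_{k=0}^{\kappa}\binom{3\kappa}k\le2^\kappa\sum_{k=0}^{3\kappa}\binom{3\kappa}k2^{-k}=(27/4)^\kappa.$$
This completes the proof of Theorem A. ∎

## 5. Proof of Theorem C

We associate to each rigid isotopy class an extremal polynomial together with an unordered set of contact points. Extremal polynomials of a similar kind were studied by Raffalli [R]. Step 2 is the usual Lagrange multiplier argument for infinitely many constraints, which goes back to F. John.

Now let $V$ be the space of *real* forms of degree $d$ in $n+1$ variables, with any Euclidean structure. Put $N=\dim V=\binom{n+d}n$. Let $S\subset\mathbb R^{n+1}$ be the unit sphere, and set
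$$Q(x,f)=\sum_{j=0}^n(\partial_jf(x))^2,\qquad\Omega=\{f\in V:Q(x,f)>0\text{ for all }x\in S\}.$$

The set $\Omega$ is open and semialgebraic, and it contains $V\setminus\{\Delta=0\}$. A form in $\Omega\cap\{\Delta=0\}$ has at least two singular points, namely a non-real one and its conjugate. Since $\mathcal I\to\{\Delta=0\}$ is birational, these forms have codimension at least two. Removing them does not disconnect any component of $\Omega$. Hence $R(n,d)\le b_0(\Omega)$.

Let $\mathcal P$ be the space of real polynomials of degree at most $4d$ on $\mathbb R^{n+1}$. For $0\le p\le N$, let
$$M_p\subset V\times S^p\times\mathbb R_{>0}^p$$
be the open set of points $(f,x_1,\dots,x_p,\lambda_1,\dots,\lambda_p)$ at which the vectors $\nabla_fQ(x_i,f)\in V$ are linearly independent. For $(g,\rho)\in V\times\mathcal P$, define a function on $M_p$ by
$$\mathcal L_p=\tfrac12|f-g|^2-\sum_{i=1}^p\lambda_i\big(Q(x_i,f)-\rho(x_i)\big).$$
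The symmetric group on $p$ letters preserves $\mathcal L_p$. It acts freely on $M_p$, because the $x_i$ are distinct.

**Step 1. For almost all $(g,\rho)$, every critical point of every $\mathcal L_p$ is nondegenerate.**

Fix a point of $M_p$. The differential of $\mathcal L_p$ there depends affinely on $(g,\rho)$, with linear part
$$(g,\rho)\longmapsto\Big(-g,\ \big(\lambda_i\,d(\rho|_S)(x_i)\big)_i,\ \big(\rho(x_i)\big)_i\Big).\tag{5}$$
By linear independence, there are $v_i\in V$ such that the polynomials
$$u_i(x)=\langle v_i,\nabla_fQ(x,f)\rangle$$
satisfy $u_i(x_j)=\delta_{ij}$. They have degree at most $2d-2$.

As $\ell$ runs over affine linear functions, $u_i^2\ell\in\mathcal P$ has arbitrary first jet at $x_i$ and zero first jet at every other $x_j$. So (5) is onto. By parametric transversality, $d\mathcal L_p$ is transverse to the zero section for almost all $(g,\rho)$.

**Step 2. Each component of $\Omega$ yields a critical point.**

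Choose a form $f_j$ in each of the finitely many components $\Omega_j$. The conditions
$$0<\rho(x)<Q(x,f_j)\qquad\text{for all }x\in S\text{ and all }j$$
define a nonempty open subset of $\mathcal P$. Fix $(g,\rho)$ as in Step 1, with $\rho$ in this subset.

The set $K=\{f:Q(\cdot,f)\ge\rho\text{ on }S\}$ is closed in $V$ and contained in $\Omega$. Hence $K\cap\Omega_j$ is closed, and it contains $f_j$. Let $f$ be a point of $K\cap\Omega_j$ nearest to $g$. Put
$$A=\{x\in S:Q(x,f)=\rho(x)\}.$$
Let $\mathcal C$ be the convex cone generated by the vectors $\nabla_fQ(x,f)$ for $x\in A$, with $\mathcal C=\{0\}$ if $A$ is empty. On the compact set $A$, Euler's identity gives
$$\langle f,\nabla_fQ(x,f)\rangle=2\rho(x)>0.\tag{6}$$
It follows that $\mathcal C$ is closed.

We claim that $f-g\in\mathcal C$. Otherwise there is $v\in V$ with $\langle v,f-g\rangle<0$ and $\langle v,\nabla_fQ(x,f)\rangle\ge0$ on $A$. By (6), after adding a small positive multiple of $f$ to $v$, both inequalities are strict. The second then holds on a neighbourhood of $A$. On that neighbourhood, for $t>0$,
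$$Q(x,f+tv)=Q(x,f)+t\langle v,\nabla_fQ(x,f)\rangle+t^2Q(x,v)\ge\rho(x).$$
Outside it, the same inequality holds for small $t$ by compactness. So for small $t>0$, the form $f+tv$ lies in $K\cap\Omega_j$ and is nearer to $g$ than $f$ is. This contradiction proves the claim.

By Carathéodory's theorem for cones,
$$f-g=\sum_{i=1}^p\lambda_i\nabla_fQ(x_i,f)$$
with $x_i\in A$, $\lambda_i>0$, and linearly independent gradients. Each $x_i$ minimizes $Q(\cdot,f)-\rho$ on $S$, with value zero. Thus $(f,x_i,\lambda_i)$ is a critical point of $\mathcal L_p$.

Different components give different $f$, and hence different orbits of the symmetric group. If $\nu_p$ denotes the number of critical points of $\mathcal L_p$, then
$$b_0(\Omega)\le\sum_{p=0}^N\frac{\nu_p}{p!}.\tag{7}$$

**Step 3. Bounding $\nu_p$.**

We use two standard consequences of the affine Bézout inequality [H, HS]:

- the degree of a product of affine varieties is at most the product of their degrees;
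- on an irreducible affine variety $X$, any family of polynomials of degree at most $3$ has at most $3^{\dim X}\deg X$ isolated common zeros.

Let $S_{\mathbb C}\subset\mathbb C^{n+1}$ be the complexified sphere. Embed $S_{\mathbb C}\times\mathbb C$ in an affine space by
$$(x,\lambda)\longmapsto(x^\alpha,\lambda x^\alpha)_{|\alpha|\le4d}.$$
The image $Y$ has dimension $n+1$. Its projective closure is the product of an $n$-dimensional quadric and $\mathbb P^1$, embedded by $\mathcal O(4d,1)$. So $\deg Y=2(n+1)(4d)^n$.

Where all $\lambda_i\ne0$, the critical points of the complexified $\mathcal L_p$ are defined by
$$f-g=\sum_i\lambda_i\nabla_fQ(x_i,f),\qquad Q(x_i,f)=\rho(x_i),\qquad\xi\big(Q(\cdot,f)-\rho\big)(x_i)=0.$$
Here $\xi$ runs over the infinitesimal rotations of $\mathbb C^{n+1}$. These linear vector fields span the tangent spaces of $S_{\mathbb C}$ and do not increase degrees.

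On $V_{\mathbb C}\times Y^p$, each equation has degree at most two in $f$, and degree at most one in the remaining coordinates taken together. Its total degree is therefore at most three.

By Step 1, each real critical point has invertible Hessian, so it is an isolated complex solution. Hence
$$\nu_p\le3^{N+(n+1)p}(\deg Y)^p=3^N\beta^p,\qquad\beta=6(n+1)(12d)^n.$$
Substituting in (7) gives
$$R(n,d)\le3^N\sum_{p\ge0}\frac{\beta^p}{p!}=3^Ne^\beta.$$
This proves Theorem C. ∎
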